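\documentclass[11pt]{amsart}
\usepackage{amssymb}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\A{{\mathbb A}}
\def\O{{\mathcal O}}\def\L{{\mathcal L}}\def\X{{\mathcal X}}\def\K{{\mathbf K}}
\def\GL{{\rm GL}}\def\SL{{\rm SL}}\def\PGL{{\rm PGL}}
\def\Ad{{\rm Ad}\,}\def\Nrd{{\rm Nrd}\,}\def\vol{{\rm vol}}
\def\fa{{\mathfrak a}}\def\fd{{\mathfrak d}}\def\ff{{\mathfrak f}}
\def\fm{{\mathfrak m}}\def\fp{{\mathfrak p}}\def\hf{{\tfrac12}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Subconvexity for growing discriminant]{Subconvexity problems on Hilbert modular varieties of growing discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We break the convexity bound, in the discriminant of the base field, for the Rankin--Selberg $L$-function of an arbitrary pair of cusp forms on $\GL(2)$ and for the central value of an arbitrary triple product $L$-function. The base field ranges over all number fields of a given degree. Both results come from a bound for the fourth moment of Hilbert--Maass forms, which we obtain from the Maass correspondence. The proof uses the recent zero-free half-plane for Dedekind zeta functions.
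\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:1}

This paper concerns central values of $L$-functions over a number field $F$ which is itself allowed to vary. Our tools are the Maass correspondence for ternary quadratic forms over $F$ and Hecke's formula for averages over the class group.

Cohen \cite{Co} used these two tools to extend Duke's theorem \cite{Du} to the Hilbert modular variety of a fixed field $F$. Her result was subject to a subconvex bound in the relative discriminant of a quadratic extension of $F$. Venkatesh \cite{Ve} supplied that bound, and Michel and Venkatesh \cite{MV} then solved the subconvexity problem for $\GL(2)$ over a fixed field. In such results the absolute discriminant $D$ of $F$ appears only as a loss. Yet $F$ does vary in natural families, for instance among the Humbert surfaces of \cite{Co}, and $D$ is part of the conductor.

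Let $\A$ be the adele ring of $F$. We write the analytic conductor of an automorphic representation $\pi$ of $\GL_m(\A)$ as $D^mQ(\pi)$, so that $Q(\pi)$ accounts for the level and the archimedean parameters. All $L$-functions are taken without their archimedean factors, and all central characters are unitary. For an $L$-function of degree $m$ over $F$, the convexity bound in the $D$-aspect is $D^{m/4+\varepsilon}$. The Rankin--Selberg $L$-functions, for which $m=4$, include those that measure twisted Weyl sums over Heegner points \cite{Wa}. Our main result is as follows.

\begin{theorem}\label{t:rs}
For every $n\ge1$ there is $\delta>0$ with the following property. Let $F$ be a number field of degree $n$, and let $\pi,\sigma$ be cuspidal automorphic representations of $\GL_2(\A)$. Then
$$L(\hf,\pi\times\sigma)\ll_n Q(\pi)Q(\sigma)\,D^{1-\delta}.$$
\end{theorem}

Twisting $\sigma$ by $|\cdot|^{it}$ gives the same saving on the whole critical line. The method also reaches degree $8$.

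\begin{theorem}\label{t:triple}
For every $n\ge1$ there is $\delta>0$ with the following property. Let $F$ be a number field of degree $n$. Let $\pi_1,\pi_2,\pi_3$ be cuspidal automorphic representations of $\GL_2(\A)$ with $Q(\pi_i)\le Q$, whose central characters have trivial product. Then
$$L(\hf,\pi_1\times\pi_2\times\pi_3)\ll_{n,Q}D^{2-\delta}.$$
\end{theorem}

All the representations vary with $F$. We assume nothing about the signature, class number or Galois group of $F$, and we do not assume the Ramanujan conjecture. We do rely on a recent preprint of Liu \cite{Liu}, which gives a zero-free half-plane for $\zeta_F$. It enters only through (\ref{zeta}) and (\ref{primes}) below. For abelian $F$ these also follow from \cite{OAI}.

The results have limits. We have not computed $\delta$. The bound of Theorem \ref{t:rs} is subconvex only while $Q(\pi)Q(\sigma)$ is at most a small power of $D$, so it does not give a rate of equidistribution for Heegner points that is uniform in $F$.

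Here is the idea of the proof. The Hilbert modular variety of $F$ has volume about $D^{3/2}$. Rescale its measure to be a probability measure. Then $L(\hf,\pi\times\sigma)$ is about $D^{3/4}$ times the integral of two normalized cusp forms against a normalized Eisenstein series. It therefore suffices to prove that
\begin{equation}\label{goal}
\|\varphi\|_4^4\ll D^{1/2-\delta}
\end{equation}
for normalized Hecke cusp forms $\varphi$. In particular, such a form cannot concentrate on any set of measure $D^{-1/2}$. Now $|\varphi|^2$ is the Maass lift of a function of half-integral weight, namely a cusp form times a Jacobi theta function. We estimate the norm of this product by mean values over the class group. By the Rallis inner product formula, the squared norm of the Maass lift is governed by the central values on $\PGL(2)$. Their convexity bound is exactly $D^{1/2}$, so any improvement of it gives (\ref{goal}).

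The paper is arranged as follows. In \S\ref{s:2} we fix normalizations and state the results that we quote. In \S\ref{s:3} we derive three mean value estimates from Hecke's formula and the large sieve. In \S\ref{s:4} we bound a twisted cubic moment, and in \S\ref{s:5} we deduce a saving in $D$ for Hecke characters and for $\PGL(2)$. These savings are only steps towards our theorems, and we prove them for want of a reference. In \S\ref{s:6} we prove (\ref{goal}) for all quaternion algebras, and in \S\ref{s:7} we deduce the theorems.

Over a fixed field, subconvexity for $\GL(2)\times\GL(2)$ with one form fixed is proved in \cite{Mi}, \cite{HM}, \cite{MV}, and recently with better exponents in \cite{HY}. When the field varies, \cite{Liu} gives a saving at once for Hecke characters of finite order, hence for $L$-functions having such a factor. We know of no earlier power saving in $D$ for a general pair $\pi,\sigma$.

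Several ingredients are borrowed. The identity behind \S\ref{s:4} is Motohashi's \cite{Mo}, used in the direction of \cite{CI}; see also \cite[\S4.5]{MV} and \cite{Ne1}. We derive a truncated form of it from Wu's pre-trace formula on the space of matrices \cite{Wu}. The amplifier in Proposition \ref{p:gl2} is that of \cite{DFI}, and the use of ideal lattices in \S\ref{s:3} is in the spirit of \cite{ELMV}. The factorization of the Shimizu kernel in \S\ref{s:6} was used by Qiu \cite{Qi} and Nelson \cite{Ne2}. Here it replaces the first moment of $\GL(3)\times\GL(2)$ $L$-functions of \cite{Li2}; compare the treatment of the weight aspect in \cite{BKY}.

\section{Normalizations and known estimates}\label{s:2}

We may assume that $D$ is large in terms of $n$. Put $R=D^\eta$, where $\eta>0$ is small. The letter $C$ denotes a constant that depends on $n$ but \emph{not on $\eta$}, and may change from line to line. We write $X\prec Y$ for $|X|\ll_{n,\eta}R^CY$, and $X\approx Y$ for $X\prec Y\prec X$. Thus anything that is $O_\varepsilon(D^\varepsilon)$ is $\prec1$.

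We quote the following facts.

\smallskip\noindent{\bf (i)} The convexity bound holds for Rankin--Selberg $L$-functions in $\Re s\ge0$, together with the corresponding bounds for their derivatives and residues. The implied constants depend only on $\varepsilon$, $n$ and the ranks (\cite{Li1}, \cite[Lemma 3.2]{HT}). By \cite{GJ} this applies to $\Ad\pi$.

\smallskip\noindent{\bf (ii)} Cuspidal representations of $\GL_2(\A)$ satisfy the Ramanujan bound with exponent $7/64$ at every place \cite{BB}. If the central character is trivial, then $L(\hf,\pi)\ge0$ \cite{Gu}.

\smallskip\noindent{\bf (iii)} The residue of $\zeta_F$ at $1$ is $D^{o(1)}$, and $|L(1,\chi)|\gg_{n,\varepsilon}(DQ(\chi))^{-\varepsilon}$ for every unitary Hecke character $\chi$. These follow from the Brauer--Siegel theorem and the classical zero-free region.

\smallskip\noindent{\bf (iv)} There is an absolute $b<1$ such that no $\zeta_F(s)$ vanishes in $\Re s>b$ \cite[Theorem 17.1]{Liu}. By the Borel--Carath\'eodory and Phragm\'en--Lindel\"of theorems, there is then $\delta_0\in(0,\frac14)$ with
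\begin{equation}\label{zeta}
\zeta_F(\hf+it)\ll_n(1+|t|)^{n/4}D^{1/4-\delta_0}.
\end{equation}
By the explicit formula,
\begin{equation}\label{primes}
\#\{\fp:P\le N\fp\le2P\}\gg P/\log P\qquad(R\le P\le D).
\end{equation}

\smallskip
Let $\O$ be the ring of integers of $F$ and $\fd$ the different. We use the standard additive character of $\A/F$. For a semisimple group $G$ we give $[G]=G(F)\backslash G(\A)$ its Tamagawa measure. On $\A^\times/F^\times=\A^1/F^\times\times\R_{>0}$, we let $dy$ be the product of the probability measure and $d|y|/|y|$. We let $d^\times y$ be the usual measure with $\vol(\widehat\O^\times)=1$. Then $d^\times y=V\,dy$ with $V\approx D^{1/2}$, by (iii). Put $a(y)={\rm diag}(y,1)$.

The set $S$ will contain the places above $2$ and $\infty$ and those where the given representations ramify. The product of the norms of its finite places will be $\prec1$. Local discriminants and local Euler factors at $S$ then only contribute factors $\approx1$. With $\K$ the standard maximal compact subgroup of $\PGL_2(\A)$ or $\SL_2(\A)$, we have
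\begin{equation}\label{vols}
\vol(\widehat\O^S)\approx D^{-1/2},\qquad\vol(\K^S)\approx D^{-3/2}.
\end{equation}

A Schwartz function over $F_S$, or a smooth vector in a representation over $F_S$, is called \emph{tame} if two conditions hold. Its level (and, for a function, the denominators in its support) at the finite places must be $\prec1$, and so must each of its Schwartz or Sobolev norms. Only finitely many of these norms will be used. A tame function of several variables is an absolutely convergent sum of pure tensors, with total size $\prec1$ in any given norm.

Let $\pi$ be generic and unitary on $\GL_2$, with $Q(\pi)\prec1$. Let $W_0$ be the vector in the Kirillov model of $\pi_S$ which is the indicator of the units at each finite place, and a fixed non-negative bump equal to $1$ near $1$ at each infinite place. It is tame, and every tame $W$ satisfies
\begin{equation}\label{wbound}
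W(a(y)\kappa)\prec\prod_{v\in S}\min(|y|_v^{3/8},|y|_v^{-10})\qquad(\kappa\in\K_S);
\end{equation}
see \cite[\S3.2]{MV} and (ii).

A \emph{mollifier} is a product function $k_0$ on $\GL_2(F_S)$, or on an inner form of it, of the following kind. At a finite place it is the normalized indicator of a principal congruence subgroup, the total level being $\prec1$. At an infinite place it is a non-negative bump of integral $1$ and radius $R^{-C}$ about the identity, invariant under conjugation by $\K_v$. We always choose $k_0$ so fine that $\pi(k_0)W_0-W_0$ is smaller than any required negative power of $R$, in the Sobolev norms in use. We put $k=k_0*k_0^*$.

For $W$ in the Whittaker model of $\pi_S$, let $\varphi[W]\in\pi$ be the $\K^S$-invariant form whose Whittaker function at $a(y)$ is
$$D^{1/4}\lambda_\pi(\fa)N\fa^{-1/2}\,W(a(y_S)),$$
where $\fa$ is the prime-to-$S$ part of $y\fd$. The Rankin--Selberg formula for the inner product \cite[\S2.2]{MV} and (\ref{vols}) give
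\begin{equation}\label{norm}
\langle\varphi[W],\varphi[W']\rangle=c\,L^*(\pi)\langle W,W'\rangle,\qquad c\approx1.
\end{equation}
Here $L^*(\pi)=L(1,\Ad\pi)\prec1$ if $\pi$ is cuspidal. If $\pi=\chi_1\boxplus\chi_2$, then $L^*(\pi)=|L(1,\chi_1/\chi_2)|^2$. In that case the norm is the one for which the Plancherel measure $d\pi$ is Lebesgue measure on each family $\chi_1|\cdot|^{it}\boxplus\chi_2|\cdot|^{-it}$.

Finally, let $\varphi[W]\in\pi$ and $\varphi[W']\in\sigma$ be cusp forms. Let $E$ be the Eisenstein series of a $\K^S$-invariant unit vector $e$ in $\chi_1\boxplus\chi_2$, the three central characters having trivial product. Unfolding gives
\begin{equation}\label{unfold}
\Big|\int_{[\PGL_2]}\varphi[W]\varphi[W']E\Big|\approx D^{-3/4}\,\frac{|L(\hf,\pi\times\sigma\otimes\chi_1)|}{|L(1,\chi_1/\chi_2)|}\,|Z_S(W,W',e)|,
\end{equation}
where $Z_S$ is the local Rankin--Selberg integral. To check the power of $D$, note that each of the three forms contributes $D^{1/4}$. The measure on $N\backslash\PGL_2$ contributes $D^{-1}$, and the shift by $\fd$ contributes $D^{-1/2}$.

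\section{Hecke's formula and mean values over the class group}\label{s:3}

Let $\X$ be the group of characters of $\A^1/F^\times$, extended trivially on $\R_{>0}$. Put $\chi_t=\chi|\cdot|^{it}$, and let $q(\chi,t)$ be the archimedean part of $Q(\chi_t)$. We fix a large constant $A=A(n)$ and write
$$d_\chi t=q(\chi,t)^{-A}dt,\qquad\L(\chi)=\int_\R|L(\hf,\chi_t)|\,d_\chi t.$$
A sum over $\chi\bmod\ff$ runs over the $\chi\in\X$ whose conductor divides $\ff$.

For $u\in\A^1/F^\times$ and $r>0$, let $z$ be an idele with compact part $u$ and $D^{1/2}|z|=r$. When $r=1$, the set $M_u=\{\alpha z_\infty:\alpha\in F,\ \alpha z_f\in\widehat\O\}$ is a lattice of covolume $1$ in $F_\infty\simeq\R^n$. For a Schwartz function $\Phi$ on $\A$, consider the Epstein zeta function
$$Z(u,s)=\int_0^\infty\sum_{\alpha\in F^\times}\Phi(\alpha z)\,r^s\,\frac{dr}r.$$
Hecke's formula reads
\begin{equation}\label{hecke}
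\int_{\A^1/F^\times}Z(u,s)\chi(u)\,du=V^{-1}D^{s/2}\int_{\A^\times}\Phi(z)\chi(z)|z|^s\,d^\times z.
\end{equation}

Let $\lambda_1\le\dots\le\lambda_n$ be the successive minima of $M_u$, and let $\lambda_1^*$ be the first minimum of the dual lattice. Put $H(u)=\min(\lambda_1,\lambda_1^*)^{-n/2}$. We claim that
\begin{equation}\label{count}
\#\{x\in M_u:0<\|x\|\le\rho\}\ll\rho^{n/2}H(u)\qquad(\rho\le1).
\end{equation}
Indeed, if exactly $j\ge1$ minima are at most $\rho$, the count is $\ll\rho^j/\lambda_1\cdots\lambda_j$. For $j\le n/2$ this is at most $(\rho/\lambda_1)^{n/2}$. For $j>n/2$ we use $\rho^j\le\rho^{n/2}$ and $(\lambda_1\cdots\lambda_j)^{-1}\ll\lambda_n^{n-j}\ll(\lambda_1^*)^{j-n}\ll H(u)$.

On unfolding, the mean over $u$ of the left side of (\ref{count}) is $V^{-1}$ times a sum, with logarithmic weights, over the integral ideals of norm $\ll\rho^nD^{1/2}$. This mean is therefore $\prec\rho^n$, and moreover $\lambda_1\gg D^{-1/2n}$. The dual lattices form the same family. So $H\ll D^{1/4}$, and the set where $H\ge h$ has measure $\prec h^{-2}$. Hence
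\begin{equation}\label{Hsq}
\int H(u)^2du\prec1.
\end{equation}

Now fix an ideal $\ff$ and a unitary character $\xi$ of $F_\infty^\times\times\prod_{v|\ff}\O_v^\times$, of archimedean conductor $T$. Choose $\Phi$ as follows. At $v\nmid\ff\infty$ it is $1_{\O_v}$. At $v|\ff$ it is $\bar\xi\,1_{\O_v^\times}$. At $v|\infty$ it is $\bar\xi$ times a fixed narrow bump in $|x|_v$ about $1$. Split the integral defining $Z$ at $r=1$ and apply Poisson summation for $r<1$. Then (\ref{count}), applied to $M_u$ and its dual, gives
$$Z(u,\hf+it)\prec(TN\ff)^CH(u).$$
Suppose that $\chi\bmod\ff$ agrees with $\xi$ on the maximal compact subgroup, and that the continuous parameters of $\chi_t$ are within $1$ of those of $\xi$. Then the right side of (\ref{hecke}) at $s=\hf+it$ is $\succ D^{-1/4}|L(\hf,\chi_t)|$ in absolute value. We apply Bessel's inequality in $u$, use (\ref{Hsq}), and sum over a net of characters $\xi$. This proves the following.

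\begin{lemma}\label{l:second}
We have $\displaystyle\sum_{\chi\bmod\ff}\int|L(\hf,\chi_t)|^2d_\chi t\prec N\ff^C\,D^{1/2}$. The same bound holds for $\sum_{\chi\bmod\ff}\L(\chi)^2$.
\end{lemma}

Next fix $t$, and let $\X'\subset\X$ consist of characters with conductor of norm at most $M$ and with $q(\chi,t)\le T$. By (i) and a shift of contour to $\Re s=\varepsilon$, the sum $\sum_\fa\chi(\fa)\bar\chi'(\fa)e^{-N\fa/X}$ is $\ll(DMTX)^\varepsilon D^{1/2}MT$ for distinct $\chi,\chi'\in\X'$. By duality,
\begin{equation}\label{sieve}
\sum_{\chi\in\X'}\Big|\sum_{N\fa\le X}b_\fa\chi(\fa)\Big|^2\ll(DMTX)^\varepsilon\big(X+|\X'|D^{1/2}MT\big)\sum_\fa|b_\fa|^2.
\end{equation}

Consider all $\chi\ne1$ with conductor of norm at most $M$. By Lemma \ref{l:second} we have $\sum\L(\chi)^2\prec M^{C_1}D^{1/2}$ for some $C_1=C_1(n)\ge1$. The characters with $\L(\chi)^2\le M^{-C_1}D^{1/2}$ therefore contribute $\prec D$ to $\sum\L(\chi)^4$. The others number $\prec M^{2C_1}$, and for them we use $\L(\chi)^4\ll\int|L(\hf,\chi_t)|^4d_\chi t$. The approximate functional equation for $L(\hf,\chi_t)^2$ has length $(DMT)^{1+\varepsilon}$, where $T\asymp q(\chi,t)$. So for fixed $t$ and dyadic $T$, the bound (\ref{sieve}) gives
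$$\sum|L(\hf,\chi_t)|^4\prec T^2\big(DM+M^{2C_1+1}D^{1/2}\big).$$
We obtain a fourth moment over all these moduli together.

\begin{lemma}\label{l:fourth}
If $M^{4C_1}\le D$, then the sum of $\L(\chi)^4$ over all $\chi\ne1$ with conductor of norm at most $M$ is $\prec DM$.
\end{lemma}

Finally let $\pi$ be cuspidal on $\GL_2$, with $Q(\pi)\prec1$, and let $N\ff\prec1$. For fixed $t$ there are $\prec T^CD^{1/2}$ characters $\chi\bmod\ff$ with $q(\chi,t)\le T$. For at most three of them $L(s,\Ad\pi\otimes\chi)$ has a pole, and for these we use convexity. For the rest, the approximate functional equation has length $\prec T^CD^{3/2}$. By (i), we have $\sum|\lambda_{\Ad\pi}(\fa)|^2N\fa^{-1-\varepsilon}\prec1$. After separating the ramified primes, (\ref{sieve}) gives the following.

\begin{lemma}\label{l:adj}
For $Q(\pi)\prec1$ and $N\ff\prec1$,
$$\sum_{\chi\bmod\ff}\int|L(\hf,\Ad\pi\otimes\chi_t)|^2d_\chi t\prec D^{3/2}.$$
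\end{lemma}

\section{Weyl sums on the split torus and the cubic moment}\label{s:4}

Fix a real $w\in C_c^\infty(\R_{>0})$ with $\sum_{Y\in2^\Z}w(x/Y)=1$. For $\varphi$ on $[\PGL_2]$ define the Weyl sum
$$P_Y(\varphi)=\int_{\A^\times/F^\times}\varphi(a(y))\,w(|y|/Y)\,dy.$$
Choose a finite place $v_1\notin S$ of norm $\prec1$, and a mollifier $k_0$. On the cuspidal and continuous spectrum unramified outside $S$, define
\begin{equation}\label{mu}
d\mu(\pi)=\frac1D\,\frac{L^S(\hf,\pi)}{L(\hf,\pi_{v_1})}\sum_{R^{-C_0}\le Y\le R^{C_0}}\ \sum_\varphi|P_Y(\pi(k_0)\varphi)|^2\,d\pi.
\end{equation}
Here $Y\in2^\Z$, and $\varphi$ runs over an orthonormal basis of $\pi^{\K^S}$. By (ii), $\mu$ is a \emph{non-negative} measure.

We first bound $\mu$ from below. Let $\pi$ be cuspidal, or equal to $\chi_t\boxplus\chi_t^{-1}$ with $\chi\ne1$. Suppose that
\begin{equation}\label{large}
Q(\pi)\le R^3,\qquad L(\hf,\pi)\ge R^{-3}D^{1/2}.
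\end{equation}
Put $\varphi=\varphi[\pi(k_0)W_0]$. Its constant term vanishes on averaging over $\A^1/F^\times$. So its Hecke integral is
$$I(s)=\int\varphi(a(y))|y|^{s-1/2}dy=V^{-1}D^{1/4}(N\fd^S)^{s-1/2}L^S(s,\pi)I_S(s),$$
where $\fd^S$ is the prime-to-$S$ part of $\fd$, and $I_S(\hf)\approx1$. Thus $|I(\hf)|\succ D^{1/4}$. On the other hand, (i) and (\ref{wbound}) give $I(s)\prec D^{1/4}$ for $\frac14\le\Re s\le\frac34$. By Mellin inversion, $P_Y(\varphi)\prec D^{1/4}\min(Y,1/Y)^{1/4}$. Since $\sum_YP_Y(\varphi)=I(\hf)$, we can fix $C_0=C_0(n)$ so that $|P_Y(\varphi)|\succ D^{1/4}$ for some $Y$ occurring in (\ref{mu}). Together with (\ref{norm}), this gives the following.

\begin{lemma}\label{l:lower}
Under \eqref{large}, the density of $\mu$ at $\pi$ is $\succ1/L^*(\pi)$.
\end{lemma}

We now bound the Hecke moments of $\mu$ from above. Let $\fm$ be an ideal prime to $S$ and $v_1$, with $N\fm\le D$. Define a Schwartz function $\Psi$ on $M_2(\A)$ as follows.
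\begin{itemize}
\item At $S$, take $\Psi_S=k\,|\det|^{-1}$.
\item At $v_1$, take the Fourier transform of the indicator of $\GL_2(\O_{v_1})$, formed with an unramified additive character.
\item At any other $\fp$, with $\fp^j\,\|\,\fm$ and $j\ge0$, let $\Psi_\fp(X)$ be $N\fp^{j/2}$ times the number of submodules of $\O_\fp^2$ of index $N\fp^j$ that contain both columns of $X$.
\end{itemize}
Each of $\Psi$ and $\widehat\Psi$ is supported on invertible matrices at some place. Outside $S$, the Godement--Jacquet integral of $\Psi$ acts on spherical vectors by $\vol(\K^S)$ times
\begin{equation}\label{mult}
\lambda_\pi(\fm)N\fm^{1/2-s}\,L^S(s,\pi)/L(1-s,\pi_{v_1}).
\end{equation}
This is entire for every $\pi$ in the spectrum. For Eisenstein series and for the trivial representation, the factor at $v_1$ cancels the poles.

Put $r=|z^2y_2/y_1|^{1/2}D^{1/2}$, and consider
$$J=\iiint\sum_{\gamma\in M_2(F)}\Psi\big(z\,a(y_1)^{-1}\gamma\,a(y_2)\big)\,r^2\,w\Big(\frac{|y_1|}Y\Big)w\Big(\frac{|y_2|}Y\Big)\,dz\,dy_1\,dy_2.$$
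The sum over $\gamma$ decays rapidly as $r\to\infty$, and by Poisson summation also as $r\to0$. Replace $r^2$ by $r^{2s+1}$, expand spectrally for large $\Re s$, and continue to $s=\hf$. This is legitimate because $y_1,y_2$ lie in a compact set, $k$ is smooth, and (\ref{mult}) is entire and of polynomial growth in $Q(\pi)$.

The functional $P_Y$ kills the non-trivial characters of the determinant. By (i), the trivial representation contributes $\prec N\fm\,D^{-1/2}$. Since $DV^{-1}\vol(\K^S)\approx D^{-1}$, we obtain
\begin{equation}\label{spec}
\int\lambda_\pi(\fm)\,d\mu(\pi)\prec\max_Y|J|+N\fm\,D^{-1/2}.
\end{equation}

We turn to the geometric side. Take Fourier transforms for the pairing ${\rm tr}(X_1X_2^\iota)$, where $\iota$ is the adjugate. Outside $S\cup\{v_1\}$, the transform $\widehat\Psi$ is a multiple of the translate of $\Psi$ by a central idele generating $\fd\fm$. Poisson summation therefore turns the part $r<N\fm^{-1/2}$ of $J$ into an integral of the same shape over $r\succ N\fm^{-1/2}$, with the tame function at $S\cup\{v_1\}$ replaced by its transform. The support property is preserved. So it suffices to treat the range $r\succ N\fm^{-1/2}$.

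The entries of $\gamma=\left(\begin{smallmatrix}\alpha_1&\alpha_2\\\alpha_3&\alpha_4\end{smallmatrix}\right)$ are multiplied by
$$z_1=zy_2/y_1,\quad z_2=z/y_1,\quad z_3=zy_2,\quad z_4=z.$$
These satisfy $z_1z_4=z_2z_3$ and $r_i:=D^{1/2}|z_i|\approx r$. We fix their norms and average over their compact parts, any three of which are independent and uniformly distributed.

Write $\Psi$ as a sum of tensors $\Phi_1\otimes\dots\otimes\Phi_4$, of total size $\prec N\fm^C$. Let $\theta_i(\chi)$ be the average of $\chi(z_i)\sum_{\alpha\in F^\times}\Phi_i(\alpha z_i)$ over the compact part of $z_i$. It vanishes unless $\chi$ is a character modulo $\fm\ff$, for a fixed $\ff$ supported on $S\cup\{v_1\}$ with $N\ff\prec1$. Invert (\ref{hecke}) on the lines $\Re s=1+\varepsilon$ and $\Re s=\hf$, and use (\ref{zeta}). Up to factors $N\fm^C$, we find
\begin{equation}\label{thetas}
\begin{gathered}
\theta_i(1)\prec r^{-1},\qquad\theta_i(1)-|z_i|^{-1}{\textstyle\int_\A}\Phi_i\prec r^{-1/2}D^{-\delta_0},\\
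\theta_i(\chi)\prec r^{-1/2}D^{-1/4}\L(\chi)\quad(\chi\ne1).
\end{gathered}
\end{equation}
The range $r>D^C$ is negligible by rapid decay, so integration over $r$ costs at most a logarithm. Only invertible $\gamma$ contribute, and we divide their contribution into three parts.

\smallskip\noindent{\bf Case (a): two entries vanish.} Then $\gamma$ is diagonal or antidiagonal. A submodule of $\O_\fp^2$ of index $N\fp^j$ meets the axes in $\fp^{i}$ and $\fp^{i'}$ for some $i,i'\le j$, and at most $N\fp^{i+i'-j}$ submodules have given $i,i'$. Requiring the two entries to lie in $\fp^i$ and $\fp^{i'}$ saves $N\fp^{-i-i'}$ in the first bound of (\ref{thetas}). So the local factor at $\fp$ is at most $(j+1)^2N\fp^{-j/2}$. These matrices contribute $\prec N\fm^{-1/2}$ to $J$.

\smallskip\noindent{\bf Case (b): at most one entry vanishes, trivial character.} This part of the average is
$$\prod_i\theta_i(1)+\sum_j\Phi_j(0)\prod_{i\ne j}\theta_i(1).$$
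Replace each $\theta_i(1)$ by its main term in (\ref{thetas}). The error is $\prec N\fm^Cr^{-5/2}D^{-\delta_0}$, which contributes $\prec N\fm^CD^{-\delta_0}$ to $J$. Summed over the tensors, the main terms are multiples of the integrals of $\Psi$ over $M_2(\A)$ and over the four coordinate hyperplanes. These equal $\widehat\Psi(0)$ and the integrals of $\widehat\Psi$ over four lines of singular matrices, so they all vanish.

\smallskip\noindent{\bf Case (c): non-trivial characters.} These occur only when no entry vanishes. They give $\sum_{\chi\ne1}\theta_1(\chi)\theta_2(\bar\chi)\theta_3(\bar\chi)\theta_4(\chi)$, which contributes $\prec N\fm^CD^{-1}\sum_\chi\L(\chi)^4$.

For squarefree $\fm$ we need more precision. Let $\fp\,|\,\fm$ have norm $p$. On $M_2(\O_\fp)$ we have
$$\Psi_\fp=\frac{p^{1/2}}{p-1}\sum_{\psi}\psi(\alpha_1\alpha_4)\bar\psi(\alpha_2\alpha_3)+p^{1/2}\,1_{\fp|\alpha_1\alpha_4}1_{\fp|\alpha_2\alpha_3}+p^{3/2}\,1_{\fp|\gamma},$$
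where $\psi$ runs over the characters of $(\O/\fp)^\times$, extended by zero. For a given $\chi$ only one $\psi$ contributes. On $\Re s=\hf$ every local Tate integral is $O(1)$, and it is $O(p^{-1/2})$ if its variable is restricted to $\fp$. Hence each of the three terms gives $O(p^{-1/2})$.

\smallskip
Collecting the three cases in (\ref{spec}), we have proved the following.

\begin{proposition}\label{p:moment}
Let $\fm$ be prime to $S$ and $v_1$, with $N\fm\le D$. Then
$$\int\lambda_\pi(\fm)\,d\mu(\pi)\prec N\fm^{-1/2}+N\fm^CD^{-\delta_0}+\frac{\kappa(\fm)}D\sum_{\substack{\chi\bmod\fm\ff\\\chi\ne1}}\L(\chi)^4.$$
Here $\kappa(\fm)=N\fm^{-1/2}$ if $\fm$ is squarefree, and $\kappa(\fm)=N\fm^C$ in general.
\end{proposition}

\section{Hecke characters and forms on $\PGL(2)$}\label{s:5}

Let $P=R^{C_2}$, where $C_2$ is large compared with the exponents implicit in $\prec$. We then take $\eta$ small in terms of $C_2$. Let $\mathcal P$ be the set of primes with norm in $[P,2P]$. They lie outside $S\cup\{v_1\}$, and $|\mathcal P|\succ P$ by (\ref{primes}).

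Suppose first that $\chi\ne1$, that $Q(\chi_{t_0})\le R$, and that $|L(\hf,\chi_{t_0})|\ge D^{1/4}/R$. The derivative in $t$ is $\prec D^{1/4}$. So $\pi_t=\chi_t\boxplus\chi_t^{-1}$ satisfies (\ref{large}) for $|t-t_0|\le R^{-C}$. Put
$$\mathcal A(\pi)=\sum_{\fp\in\mathcal P}\bar\chi_{t_0}(\fp)\lambda_\pi(\fp),\qquad\beta=\sum_{\fp\in\mathcal P}\bar\chi_{t_0}(\fp)^2.$$
At $t=t_0$ the function $\mathcal A(\pi_t)$ has value $|\mathcal P|+\beta$ and derivative $-i(|\mathcal P|-\beta)\log P+O(|\mathcal P|)$. One of these is $\gg|\mathcal P|$ in absolute value, and the second derivative is $O(|\mathcal P|\log^2P)$ everywhere. Hence $|\mathcal A(\pi_t)|\succ P$ on a subinterval of length $\succ1$. We may also keep $|t|\succ1$ there, so that $L^*(\pi_t)\prec1$. Lemma \ref{l:lower} gives
\begin{equation}\label{amplow}
\int|\mathcal A|^2d\mu\succ P^2.
\end{equation}

Now expand the square. By Proposition \ref{p:moment} and Lemma \ref{l:fourth}, the total mass of $\mu$ is $\prec1$. By (ii), the diagonal terms therefore contribute $\prec P^{3/2}$. To the other terms we apply Proposition \ref{p:moment} with $\fm=\fp\fp'$. A character ramified at exactly $j\le2$ primes of $\mathcal P$ occurs for $O(P^{2-j})$ pairs $\fp,\fp'$, and its conductor has norm $\prec P^j$. Lemma \ref{l:fourth} shows that the fourth moments sum to $\prec DP^2$. Therefore
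$$\int|\mathcal A|^2d\mu\prec P^{3/2}+P+P^CD^{-\delta_0}+P^{-1}D^{-1}\cdot DP^2\prec P^{3/2}.$$
This contradicts (\ref{amplow}).

So $|L(\hf,\chi_{t_0})|<D^{1/4-\eta}$ when $\chi\ne1$ and $Q(\chi_{t_0})\le D^\eta$. For $\chi=1$ we have (\ref{zeta}). For $Q(\chi_{t_0})>D^\eta$ we use convexity. Together these give the following.

\begin{proposition}\label{p:gl1}
There is $\delta_1=\delta_1(n)>0$ such that every unitary Hecke character $\chi$ satisfies $L(\hf,\chi)\ll_nQ(\chi)^{1/2}D^{1/4-\delta_1}$.
\end{proposition}

Combining this with Lemma \ref{l:second}, we get $\sum_{\chi\bmod\fm\ff}\L(\chi)^4\prec N\fm^CD^{1-2\delta_1}$. Here $\eta$ may be chosen afresh. With $\delta'=\min(\delta_0,2\delta_1)$, Proposition \ref{p:moment} becomes
\begin{equation}\label{mom2}
\int\lambda_\pi(\fm)\,d\mu(\pi)\prec N\fm^{-1/2}+N\fm^CD^{-\delta'}.
\end{equation}

Suppose that a cuspidal $\pi_0$ satisfies (\ref{large}). Since $\lambda(\fp)^2-\lambda(\fp^2)=1$, there is $j\in\{1,2\}$ such that $|\lambda_{\pi_0}(\fp^j)|\ge\hf$ for at least half of the primes in $\mathcal P$. Let $\mathcal A(\pi)$ be the sum of $\lambda_\pi(\fp^j)\,{\rm sgn}\,\lambda_{\pi_0}(\fp^j)$ over these primes. Then (\ref{amplow}) holds by Lemma \ref{l:lower}. By the Hecke relations, $\mathcal A^2$ is a constant $O(P)$ plus $O(P^2)$ terms $\pm\lambda_\pi(\fm)$ with $P^2\le N\fm\le16P^4$. So (\ref{mom2}) gives $\int\mathcal A^2d\mu\prec P+P^CD^{-\delta'}$, again a contradiction. Using convexity for larger conductors, we obtain the following.

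\begin{proposition}\label{p:gl2}
There is $\delta_2=\delta_2(n)>0$ such that every cuspidal automorphic representation $\pi$ of $\PGL_2(\A)$ satisfies $L(\hf,\pi)\ll_nQ(\pi)^{1/2}D^{1/2-\delta_2}$.
\end{proposition}

\section{The Maass correspondence and the fourth moment}\label{s:6}

Let $B$ be a quaternion algebra over $F$, possibly split, and put $G=B^\times/F^\times$. We use a maximal order $\O_B$ to define $\K\subset G(\A)$. Let $\pi$ be cuspidal on $\GL_2(\A)$ with $Q(\pi)\le R$, and suppose that it has a Jacquet--Langlands transfer $\pi^B$ to $B^\times(\A)$. Then $B$ splits outside $S$. For a mollifier $k_0$ put
\begin{equation}\label{u}
u(x)=L(1,\Ad\pi)\sum_\varphi|(\pi^B(k_0)\varphi)(x)|^2,
\end{equation}
where $\varphi$ runs over an orthonormal basis of the $\K^S$-invariant vectors of $\pi^B$. This is a $\K$-invariant function on $[G]$, and $\int u\prec1$. We shall bound its $L^2$-norm.

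We first write $u$ as a theta lift. Let $\theta(g,h)$ be the theta kernel of the quadratic space $(B,\Nrd)$, extended to similitudes. We attach it to the Schwartz function $\Psi$ which is the indicator of $\O_B$ outside $S$ and satisfies $\Psi_S(x^\iota)=k(x)|\Nrd x|^{-1}$. Shimizu's theorem says that this kernel lifts $\pi^B\otimes\overline{\pi^B}$ to $\pi$, and conversely (\cite{Sh}; see also \cite{Wa}, \cite{Ic}).

Let $f_{\varphi,\varphi'}\in\pi$ be the lift of $\varphi\otimes\bar\varphi'$. Unfolding the sum over elements of norm one shows that its Whittaker function at $a(y)$ is
\begin{equation}\label{whit}
|y|\int_{\Nrd x=y}\Psi(x^\iota)\,\langle\pi^B(x)\varphi,\varphi'\rangle\,dx.
\end{equation}
At $v\notin S$, the local factor of (\ref{whit}) is $\vol(\SL_2(\O_v))\lambda_\pi(y\O_v)|y|_v^{1/2}$.

Let $f$ be the translate of $\varphi[W_0]$ by $a(d^{-1})$, where the idele $d$ generates $\fd^S$. Then $\|f\|\prec1$. Since $W_0=1$ on the reduced norms of the support of $k$, the formulae (\ref{vols}), (\ref{norm}) and (\ref{whit}) give
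$$\langle f_{\varphi,\varphi'},f\rangle=c\,L(1,\Ad\pi)\,\langle\pi^B(k)\varphi,\varphi'\rangle,\qquad c\approx D^{-3/2}D^{-1/4}.$$
The lifts in the two directions are adjoint, up to a ratio of Tamagawa numbers. So these inner products are the coefficients of the lift of $\bar f$ in the basis $\bar\varphi\otimes\varphi'$. Restrict that lift to the diagonal copy of $G$, which acts on $B$ by conjugation. We find
\begin{equation}\label{lift}
u(x)=c'\int_{[\SL_2]}\theta(g,x)\bar f(g)\,dg,\qquad c'\approx D^{7/4}.
\end{equation}

Write $B=F\oplus B_0$, where $B_0$ is the space of elements of trace zero. As $S$ contains the places above $2$, the function $\Psi$ is a sum of tensors $\Psi_1\otimes\Psi_3$ that are indicators of the integral points outside $S$ and have total size $\prec1$ at $S$. Each tensor has kernel $\theta_1(g)\theta_3(g,x)$, with $g$ in the metaplectic group. Here $\theta_1$ is a Jacobi theta function and $\theta_3$ is the kernel of the Maass correspondence. For a cusp form $h$ on $[G]$, put $\Theta(h)=\int_{[G]}\theta_3(\cdot,x)h(x)\,dx$. By (\ref{lift}), the contribution of one tensor to $\int uh$ is
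\begin{equation}\label{cs}
\prec D^{7/4}\,\|\bar f\theta_1\|\,\|\Theta(h)\|,
\end{equation}
with norms taken over $[\SL_2]$. We estimate the two norms in turn.

By Poisson summation in one variable,
$$|\theta_1(g)|^2=\vol(\widehat\O^S)\sum_{\xi\in F^2}\Phi(\xi g),$$
where $\Phi_S$ is tame and $\Phi^S$ is the indicator of $\widehat\O\times\fd^{-1}\widehat\O$. Outside $S$, the functions $\Phi$ and $f$ are fixed by the same maximal compact subgroup of $\GL_2$.

For the term $\xi=0$, expand $y\mapsto\int_{[\SL_2]}|f(ga(y))|^2dg$ in quadratic characters. Only the $\chi$ with $\pi\otimes\chi\simeq\pi$ occur, and there are at most four of them. So $\int_{[\SL_2]}|f|^2\ll\|f\|^2\prec1$.

For the other terms put
$$m(y)=\int_{[\SL_2]}|f(ga(y))|^2\sum_{\xi\ne0}\Phi(\xi ga(y))\,dg.$$
The Mellin transform of $m$ is a Rankin--Selberg integral on $\GL_2$. For $\Re s>1$, unfolding gives
$$\int m(y)\chi(y)|y|^sdy=c_\chi\,(N\fd^S)^{2s-2}\,L^S(s,\Ad\pi\otimes\chi)\,L^S(s,\chi)\,Z_S(s,\chi),$$
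with $|c_\chi|\approx1$. By (\ref{wbound}), the local integral $Z_S$ is holomorphic for $\Re s>\frac14$. It vanishes unless the conductor of $\chi$ divides a fixed ideal $\ff$ with $N\ff\prec1$. Integration by parts along $a(y)$ gives $Z_S(s,\chi)\prec q(\chi,\Im s)^{-A}$ for $\hf\le\Re s\le2$.

Now invert the Mellin transform and move the contour to $\Re s=\hf$. We cross a pole at $s=1$ only when $\pi\otimes\chi\simeq\pi$, and its residue is $\prec1$. By Cauchy's inequality and Lemmas \ref{l:second} and \ref{l:adj},
\begin{align*}
m(1)&\prec1+D^{-1}\sum_{\chi\bmod\ff}\int|L(\hf,\Ad\pi\otimes\chi_t)L(\hf,\chi_t)|\,d_\chi t\\
&\prec1+D^{-1}D^{3/4}D^{1/4}.
\end{align*}
This proves the first estimate.

\begin{lemma}\label{l:jacobi}
We have $\|\bar f\theta_1\|\prec D^{-1/4}$.
\end{lemma}

Next let $h$ be a $\K$-invariant vector in a cuspidal representation $\tau$ of $G(\A)$ that is not one-dimensional. Its Maass lift $\Theta(h)$ is cuspidal. The Rallis inner product formula (\cite{Qi}, \cite{Ya}) expresses $\|\Theta(h)\|^2$, up to a factor $\prec1$, as
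$$\vol(\K^S)\,\|\Psi_3^S\|_2^2\;L^S(\hf,\tau)\int_{G(F_S)}\langle x\cdot\Psi_{3,S},\Psi_{3,S}\rangle\,\langle\tau(x)h,h\rangle\,dx.$$
Here we have split $\Psi_3$ into its even and odd parts at each place of $S$. At a split place, and for $x\in\K_va(y)\K_v$ with $|y|\ge1$, the first matrix coefficient is $\prec|y|^{-1}$. By (ii), the second is $\ll|y|^{-3/8}\|h\|^2$. The Haar measure is $O(|y|)\,d^\times y$, so the integral is $\prec\|h\|^2$. Both $\vol(\K^S)$ and $\|\Psi_3^S\|_2^2$ are $\approx D^{-3/2}$. This proves the second estimate.

\begin{lemma}\label{l:rallis}
We have $\|\Theta(h)\|^2\prec D^{-3}L(\hf,\tau)\|h\|^2$.
\end{lemma}

We now decompose $u$ spectrally.

\smallskip\noindent{\bf Cuspidal spectrum.} Let $\Delta$ be $1$ plus the non-negative Laplacian of the symmetric space of $G(F_\infty)$. Let $\Delta_\tau$ be its eigenvalue on $\tau^\K$. The transfer of $\tau$ to $\PGL_2$ has $Q\prec\Delta_\tau^C$.

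For a finite sum $h=\sum h_\tau$, write $\int uh=\int(\Delta^ju)(\Delta^{-j}h)$, with $j=j(n)$ large. The function $\Delta^ju$ is again of the form (\ref{lift}), with another tame $\Psi_S$. The lifts $\Theta(h_\tau)$ are mutually orthogonal, since they have different Hecke eigenvalues. By (\ref{cs}), the two lemmas and Proposition \ref{p:gl2},
$$\Big|\int uh\Big|^2\prec D^{7/2-1/2-3}\sum_\tau\Delta_\tau^{-2j}L(\hf,\tau)\|h_\tau\|^2\prec D^{1/2-\delta_2}\|h\|^2.$$
So this part of $u$ has squared norm $\prec D^{1/2-\delta_2}$.

\smallskip\noindent{\bf One-dimensional spectrum.} The function $u$ is orthogonal to $\chi\circ\Nrd$ unless $\pi\otimes\chi\simeq\pi$. So this part has norm $\ll\int u\prec1$.

\smallskip\noindent{\bf Continuous spectrum.} This occurs only when $B$ is split. Apply (\ref{norm}) and (\ref{unfold}) to the terms of (\ref{u}), with $\chi_1=\chi_t$ and $\chi_2=\chi_t^{-1}$ unramified. After applying powers of $\Delta$, the local integrals sum to $\prec q(\chi,t)^{-A}$. By (iii), Proposition \ref{p:gl1} and Lemma \ref{l:adj}, this part has squared norm
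$$\prec D^{-3/2}\sum_{\chi\bmod\O}\int|L(\hf,\chi_t)L(\hf,\Ad\pi\otimes\chi_t)|^2\,\frac{d_\chi t}{q(\chi,t)}\prec D^{1/2-2\delta_1}.$$

\smallskip
With $\delta_3=\min(\delta_2,2\delta_1,\hf)$, we have proved the precise form of (\ref{goal}).

\begin{proposition}\label{p:L4}
We have $\|u\|_2^2\prec D^{1/2-\delta_3}$. Consequently, every $\K^S$-invariant $\varphi\in\pi^B$ satisfies
$$L(1,\Ad\pi)^2\,\|\pi^B(k_0)\varphi\|_4^4\prec D^{1/2-\delta_3}\,\|\varphi\|_2^4.$$
\end{proposition}

\section{Proof of Theorems \ref{t:rs} and \ref{t:triple}}\label{s:7}

We begin with Theorem \ref{t:rs}. Suppose that $Q(\pi),Q(\sigma)\le R$ and that
\begin{equation}\label{contra}
|L(\hf,\pi\times\sigma)|\ge D/R.
\end{equation}
Put $\varphi=\varphi[\pi(k_0)W_0]\in\pi$. Define $\varphi'\in\sigma$ in the same way, using the conjugate additive character. By (\ref{norm}) and Proposition \ref{p:L4},
\begin{equation}\label{prod}
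\|\varphi\varphi'\|_2^2\le\|\varphi\|_4^2\,\|\varphi'\|_4^2\prec D^{1/2-\delta_3}.
\end{equation}
The adjoint $L$-values have cancelled here, so we need no lower bound for them.

Let $\omega$ be the product of the two central characters. In $|\cdot|^{it}\boxplus\omega^{-1}|\cdot|^{-it}$, take the unit vector $e$ which is spherical outside $S$ and whose restriction to the lower unipotent group over $F_S$ is a non-negative bump of radius $R^{-C}$. If this radius is small enough, both Whittaker functions are as close to $W_0$ as we please on the support of $e$. Hence $|Z_S|\succ1$ in (\ref{unfold}) for $|t|\le R^{-C}$; compare \cite[\S3.6]{MV}.

By (i), the derivative of $L(\hf+it,\pi\times\sigma)$ is $\prec D$ for $|t|\le1$. So (\ref{contra}) gives $|L(\hf+it,\pi\times\sigma)|\succ D$ for $|t|\le R^{-C}$. On a subinterval of length $\succ1$ we also have $L(1+2it,\omega)\prec1$. Bessel's inequality for the continuous spectrum and (\ref{unfold}) now give
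$$\|\varphi\varphi'\|_2^2\succ D^{-3/2}\cdot D^2=D^{1/2}.$$
Comparing with (\ref{prod}), we get $D^{\delta_3}\ll D^{C\eta}$. This is false for small $\eta=\eta(n)$ and large $D$.

Hence $L(\hf,\pi\times\sigma)\ll D^{1-\eta}$ whenever $Q(\pi),Q(\sigma)\le D^\eta$. Otherwise $Q(\pi)Q(\sigma)>D^\eta$, and the convexity bound gives
$$L(\hf,\pi\times\sigma)\ll D^{1+\varepsilon}(Q(\pi)Q(\sigma))^{1/2+\varepsilon}\ll Q(\pi)Q(\sigma)D^{1-\eta/3}.$$
This proves Theorem \ref{t:rs}.

\medskip
For Theorem \ref{t:triple}, implied constants may also depend on $Q$. We may assume that the central value is non-zero, so that the root number is $1$. By \cite{Pr} and \cite{Lo}, there is then a quaternion algebra $B$, split outside $S$, such that $\pi_1^B\otimes\pi_2^B\otimes\pi_3^B$ carries a non-zero invariant functional at every place. For $\K^S$-invariant $\varphi_i\in\pi_i^B$, Ichino's formula \cite{Ic} and (\ref{vols}) give
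\begin{equation}\label{ichino}
\Big|\int_{[G]}\varphi_1\varphi_2\varphi_3\Big|^2\approx D^{-3/2}\,\frac{|L(\hf,\pi_1\times\pi_2\times\pi_3)|}{\prod_iL(1,\Ad\pi_i)}\,|I_S|,
\end{equation}
where
$$I_S=\int_{G(F_S)}\prod_i\langle\pi_i^B(x)\varphi_i,\varphi_i\rangle\,dx.$$
By (ii), this local integral converges absolutely and uniformly, so it is continuous in the parameters of the representations. For our choice of $B$ it is not identically zero (\cite{Ic}; see also \cite[\S3.4]{MV}).

As $n$ and $Q$ are fixed, only finitely many local fields occur at $S$. By (ii), the local representations lie in finitely many compact families. We can therefore choose unit vectors $\varphi_i^0$, of bounded level and Sobolev norms, for which $|I_S|\gg1$. The same lower bound holds for $\varphi_i=\pi_i^B(k_0)\varphi_i^0$.

The left side of (\ref{ichino}) is at most $\|\varphi_1\|_4^2\|\varphi_2\|_4^2$. By Proposition \ref{p:L4},
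$$L(\hf,\pi_1\times\pi_2\times\pi_3)\prec D^{3/2}\cdot D^{1/2-\delta_3}\,L(1,\Ad\pi_3)\prec D^{2-\delta_3}.$$
Taking $\eta$ small proves Theorem \ref{t:triple} with $\delta=\delta_3/2$.

\end{document}
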